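\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,dsfont,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{kmthm}{The Koukoulopoulos-Maynard theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\un}{\mathds{1}}
\newcommand{\dee}{\,\mathrm{d}}
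\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\num}{num}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On the error term in the Duffin-Schaeffer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any $\psi:\N\to\R_{\ge0}$, let $N(\alpha;Q)$ count the reduced fractions $a/q$ with $q\le Q$ and $|\alpha-a/q|\le\psi(q)/q$, and let $\Psi(Q)$ be its mean value. If $\Psi(Q)\to\infty$, we prove that $N=\Psi+O(\Psi^{1/2}(\log\Psi)^{5/3+\eps})$ for almost all $\alpha$. Under a mild condition on the number of small prime factors of the denominators we lower the exponent $5/3$ to $3/2$, and we show that $3/2$ is then best possible. The main step is the bound $\Psi(\log\Psi)^{1/3+o(1)}$ for the variance of $N$. We also show that this variance need not be $O(\Psi)$.
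\end{abstract}

\maketitle

\section{Introduction}

Fix a function $\psi:\N\to\R_{\ge0}$, subject to no condition of size or regularity. For $\alpha\in[0,1]$, let $N(\alpha;Q)$ be the number of coprime pairs $(a,q)\in\Z\times\N$ with $q\le Q$ and
\[
\Big|\alpha-\frac aq\Big|\le\frac{\psi(q)}q .
\]
The mean value of this count is
\[
\Psi(Q):=\int_0^1N(\alpha;Q)\dee\alpha=2\sum_{q\le Q}\frac{\phi(q)\psi(q)}q .
\]
Duffin and Schaeffer \cite{DS} conjectured that the divergence of the mean forces that of the count. This was proved in \cite{KM}.

\begin{kmthm}
If $\Psi(Q)\to\infty$, then $N(\alpha;Q)\to\infty$ for almost all $\alpha$.
\end{kmthm}

We study how close $N(\alpha;Q)$ must be to $\Psi(Q)$. Our first result has the same hypothesis.

\begin{thm}\label{thm:main}
Suppose that $\Psi(Q)\to\infty$, and let $\eps>0$. For almost all $\alpha$ we have, as $Q\to\infty$,
\begin{equation}\label{eq:main}
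N(\alpha;Q)=\Psi(Q)+O\big(\Psi(Q)^{1/2}(\log\Psi(Q))^{5/3+\eps}\big).
\end{equation}
\end{thm}

For a wide class of functions we can find the exact power of the logarithm. Let $\Omega(q;y)$ be the number of prime factors $p\le y$ of $q$, counted with multiplicity. We call $\psi$ \emph{tame} if $\Psi(Q)\to\infty$ and, for each $\eps>0$,
\begin{equation}\label{eq:tame}
\sum_{\substack{q\le Q\\ \Omega(q;\Psi(Q))>(\log\Psi(Q))^\eps}}\frac{\phi(q)\psi(q)}q\ll_{\psi,\eps}\frac{\Psi(Q)}{(\log\Psi(Q))^{1/3}}\qquad(Q\to\infty).
\end{equation}
A typical integer has $\Omega(q;y)$ close to $\log\log y$, so \eqref{eq:tame} only limits the weight of very unusual denominators. For instance, every non-increasing $\psi$ with $\Psi(Q)\to\infty$ is tame, by partial summation and the bound $\sum_{q\le x}(3/2)^{\Omega(q;y)}\ll x(\log y)^{1/2}$.

\begin{thm}\label{thm:tame}\leavevmode
\begin{enumerate}
\item If $\psi$ is tame, then \eqref{eq:main} holds with $3/2$ in place of $5/3$.
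\item There is a tame $\psi:\N\to[0,1/2]$ such that, for almost all $\alpha$,
\[
\limsup_{Q\to\infty}\frac{|N(\alpha;Q)-\Psi(Q)|}{\Psi(Q)^{1/2}\big(\log\Psi(Q)/\log\log\Psi(Q)\big)^{3/2}}>0 .
\]
\end{enumerate}
\end{thm}

In particular, no law of the iterated logarithm holds for general $\psi$. The best exponent valid for all $\psi$ lies in $[3/2,5/3]$, and we do not determine it.

The upper bounds come from a variance estimate. If $\psi$ is supported on $[1,Q]$, we write $\Psi=\Psi(Q)$ and $\Var(\psi)=\int_0^1(N(\alpha;Q)-\Psi)^2\dee\alpha$.

\begin{thm}\label{thm:var}\leavevmode
\begin{enumerate}
\item Let $\psi\neq0$ have finite support, and let $P\ge\max\{\Psi,100\}$. Then
\[
\Var(\psi)\ll\Psi\cdot\min\Big\{(\log P)^{1/3},\ 1+\max_{\psi(q)>0}\Omega(q;P)\Big\}(\log\log P)^{O(1)} .
\]
\item There are finitely supported $\psi:\N\to[0,1/2]$ with $\Psi$ arbitrarily large and $\Var(\psi)\gg\Psi\log\log\Psi$.
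\end{enumerate}
\end{thm}

For non-increasing $\psi$, and without the coprimality condition, Schmidt \cite{Schmidt} proved the analogue of \eqref{eq:main} with the exponent $2+\eps$; see \cite[Theorem 4.1]{Harman}. For arbitrary $\psi\le1/2$, the first asymptotic formula is due to Aistleitner, Borda and Hauke \cite{ABH}, whose error term was $O_C(\Psi(\log\Psi)^{-C})$. Hauke, Vazquez Saez and Walker \cite{HVW} improved the saving to $\exp(-(\log\Psi)^{1/2-\eps})$.

The closest earlier work is that of Koukoulopoulos, Maynard and Yang \cite{KMY}. For $\psi\le1/2$ they proved $\Var(\psi)\le\Psi+O_\eps(\Psi^{1+\eps})$, and deduced the error term $O(\Psi^{1/2+\eps})$. Vazquez \cite{Vazquez} gave another proof, and O'Reilly \cite{OReilly} extended the result to higher dimensions. For a recent application of their variance bound, see Hauke-Treuer and Munsch \cite{HM}. All of these proofs bound the overlap of the sets attached to two denominators one pair at a time. We obtain powers of $\log\Psi$ by exploiting cancellation between different pairs.

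\subsection*{Notation}
The letter $p$ is reserved for primes, and $v_p$ is the $p$-adic valuation. For a positive rational $\xi$ we put $\Omega(\xi)=\sum_p|v_p(\xi)|$, and $\num(\xi)$ is its numerator in lowest terms. We write $\mu$ for the M\"obius function, $e(x)=e^{2\pi ix}$, and $c_q(n)=\sum_{d\mid\gcd(q,n)}d\mu(q/d)$ for the Ramanujan sum. The symbol $\E$ denotes an average. Implied constants are absolute unless indicated otherwise.

\section{Deduction of Theorems \ref{thm:main} and \ref{thm:tame}(a) from Theorem \ref{thm:var}}

We use the Rademacher-Menshov inequality in the following form. If $X_1,\dots,X_n$ are functions with $\|\sum_{i\in I}X_i\|_2^2\le\sum_{i\in I}w_i$ for all intervals $I$, then
\begin{equation}\label{eq:RM}
\Big\|\max_{k\le n}\Big|\sum_{i\le k}X_i\Big|\Big\|_2^2\ll(\log2n)^2\sum_{i\le n}w_i .
\end{equation}
(Split $[1,k]$ into dyadic intervals and apply Cauchy-Schwarz.)

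Let $j$ be large, and let $Q_j$ be the largest integer with $\Psi(Q_j)\le2^j$. We need only consider those $j$ with $\Psi(Q_j)>2^{j-1}$. For each value taken by $\lfloor\Psi(Q)\rfloor$ on $[1,Q_j]$, mark the first and the last $Q$ at which it is taken. There are $O(2^j)$ marked points. By monotonicity, the maximum of $|N(\alpha;Q)-\Psi(Q)|$ over $Q\le Q_j$ exceeds its maximum over the marked points by at most $1$.

Apply Theorem \ref{thm:var}(a), with $P=\Psi(Q_j)$, to the restrictions of $\psi$ to subintervals of $[1,Q_j]$. Then \eqref{eq:RM} gives
\begin{equation}\label{eq:max}
\int_0^1\max_{Q\le Q_j}|N(\alpha;Q)-\Psi(Q)|^2\dee\alpha\ll_\eps2^jj^{2+\gamma+\eps}
\end{equation}
with $\gamma=1/3$. If $\psi$ is tame, we treat separately the $q$ with $\Omega(q;P)\le(\log P)^{\eps/2}$ and the remaining $q$. The latter have total mass $O(2^jj^{-1/3})$, so \eqref{eq:max} holds with $\gamma=0$ and a constant depending on $\psi$. By Markov's inequality and the Borel-Cantelli lemma, for almost all $\alpha$ the maximum in \eqref{eq:max} is at most $2^jj^{3+\gamma+2\eps}$ for all large $j$. This proves both results.\qed

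\section{Outline of the proof of Theorem \ref{thm:var}(a)}

Suppose for simplicity that $\psi(q)=q/x$ on a set $\CS$ and $\psi(q)=0$ elsewhere. By Parseval's identity, the task is roughly to compare
\[
\frac1x\sum_{x<n\le2x}\Big|\sum_{q\in\CS}c_q(n)\Big|^2\qquad\text{with}\qquad\sum_{q\in\CS}\phi(q).
\]
The primes $p>P$ can be removed by a minimal counterexample argument. Here we follow Green and Walker \cite{GW} and \cite{HVW}, whose method grew out of the GCD graphs of \cite{KM}.

For the primes $p\le P$ we cannot afford absolute values. On these primes, the passage from $\CS$ to its sum of Ramanujan sums is a unitary operator $U$, namely multiplication by a quotient of two conjugate Euler products on a torus. (The torus was used for GCD sums in \cite{ABS,LR}.) Unitarity alone loses a factor $L=\log P$. To recover it, we must show that only about $1/L$ of the squared norm of $Uf$ lies in a given dyadic interval, where $f$ is the function that encodes $\CS$.

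After a partition, the elements of the support of $f$ differ from a fixed centre at only $L^{O(1)}$ primes. Let $E$ be the logarithm of the factor by which an element exceeds the centre. The part of $U$ that changes $E$ is close to a product $R$ of plane rotations. Its conjugates $R_t=e^{itE}Re^{-itE}$ nearly satisfy
\[
R_tR_{t'}^*=-R_{t'}^*R_t ,
\]
because $\sum_p\sin(t\log p)/p$ is close to $\pm\pi/2$ for small $t\ne0$. This is modelled on the anticommutation of vertex operators in the boson-fermion correspondence \cite{Mandelstam}. Since $AA^*$ and $A^*A$ are both positive, it forces every average $A$ of the $R_t$ to be small. That settles the case in which $E$ is confined to a short interval. Finally, elements with very different values of $E$ hardly interact, because the coefficients of the $c_q$ are bounded. The factor $L^{1/3}$ is lost in this last step.

\section{Structure of the paper}

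Section \ref{sec:prelim} reduces Theorem \ref{thm:var}(a) to a mean value estimate, Proposition \ref{prop:mean}. Section \ref{sec:rough} reduces this to the case of smooth denominators, Proposition \ref{prop:smooth}. Section \ref{sec:U} deduces that case from two statements about $U$, Propositions \ref{prop:wide} and \ref{prop:thin}, which are proved in Sections \ref{sec:tensor}-\ref{sec:thin}. The examples for Theorems \ref{thm:tame}(b) and \ref{thm:var}(b) are built in Sections \ref{sec:lower} and \ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

From now on $P$ exceeds a large absolute constant, as we may assume in Theorem \ref{thm:var}(a). Put
\[
L=\log P,\qquad\Lambda=L(\log L)^2,\qquad\varpi=\prod_{p\le P}(1-1/p)\asymp1/L ,
\]
and let $J_0$ be the largest power of $2$ not exceeding $\exp((\log L)^3)$. A positive integer is \emph{smooth} if all its prime factors are at most $P$, and \emph{rough} if they all exceed $P$.

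For a finitely supported $a:\N\to\mathbb C$ and a finite non-empty $\CS\subset\N$, let
\[
F_a(n)=\sum_qa(q)c_q(n),\quad M(\CS)=\sum_{q\in\CS}\phi(q),\quad K(\CS)=\min\Big\{L^{1/3},1+\max_{q\in\CS}\Omega(q;P)\Big\}.
\]
When $J$ is a power of $2$, we cut $(1,2]$ into half-open intervals $I_1,\dots,I_J$ of equal length and set
\[
V_J(\CS;x)=\frac1{Jx}\sum_{h=1}^J\ \sup_{|a|\le\un_\CS}\ \sum_{n\in xI_h}|F_a(n)|^2\qquad(x>0).
\]
Note that $V_{2J}\le V_J$.

\begin{prop}[Mean square of sums of Ramanujan sums]\label{prop:mean}
If $M(\CS)\le P^2x$, then
\[
V_1(\CS;x)\le K(\CS)(\log L)^{O(1)}M(\CS)\qquad\text{and}\qquad V_{J_0}(\CS;x)\ll L^{-8}M(\CS).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:var}(a) assuming Proposition \ref{prop:mean}]
Let $\Delta_q=\psi(q)/q$. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\Var(\psi)=\frac2{\pi^2}\sum_{n\ge1}\frac1{n^2}\Big|\sum_qc_q(n)\sin(2\pi n\Delta_q)\Big|^2 .
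\end{equation}
For $i,k\in\Z$, put $\CS_i=\{q:2^{-i-1}<\Delta_q\le2^{-i}\}$, $\Psi_i=2^{-i}M(\CS_i)$ and
\[
T_{i,k}^2=4^{-k}\sum_{2^k<n\le2^{k+1}}\Big|\sum_{q\in\CS_i}c_q(n)\sin(2\pi n\Delta_q)\Big|^2 .
\]
Then $\sum_i\Psi_i\le\Psi$ and $\Var(\psi)\ll\sum_k(\sum_iT_{i,k})^2$. Write $l=k-i$, so that $M(\CS_i)\le2^{-l}P\cdot2^k$.

If $l\le0$, expanding the sine in its Taylor series gives $T_{i,k}^2\ll2^{l-i}V_1(\CS_i;2^k)$. If $l>0$, take $J=2^l$. Each interval $2^kI_h$ has length $2^i$, and Taylor expansion about its left endpoint $n_h$ gives
\[
\sin(2\pi n\Delta_q)=\sum_{m\ge0}\frac{(2\pi2^{-i}(n-n_h))^m}{m!}\,a_{h,m}(q),\qquad|a_{h,m}(q)|\le1 .
\]
Hence $T_{i,k}^2\ll2^{-i}V_J(\CS_i;2^k)$.

Let $K$ be the minimum in Theorem \ref{thm:var}(a). We apply Proposition \ref{prop:mean}, replacing $P$ by $e^{|l|}$ when $|l|>L$. It gives $T_{i,k}^2\ll w_l^2\Psi_i$, where
\[
w_l^2=\begin{cases}
2^{l/2}K(\log L)^{O(1)}&\text{if }l\le0,\\
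K(\log L)^{O(1)}&\text{if }0<l\le2(\log L)^3,\\
l^{-8}&\text{if }l>2(\log L)^3 .
\end{cases}
\]
By Young's convolution inequality, $\Var(\psi)\ll(\sum_lw_l)^2\Psi\le K(\log L)^{O(1)}\Psi$.
\end{proof}

The next lemma will be used for both the large and the small primes.

\begin{lem}[Probability vectors]\label{lem:vector}
Let $(\gamma_i)_{i\in\Z}$ be non-negative with sum $1$, and let $\gamma_c=1-\eta$ be its largest term. If $0<\delta\le1$, $\rho=(1+\delta)/2$ and $l\ne0$, then
\[
1-\sum_i\gamma_i^{2\rho}\gg\eta\min\{1,\delta\log(2/\eta)\}\qquad\text{and}\qquad\sum_i(\gamma_i\gamma_{i+l})^\rho\le3\eta^\rho .
\]
\end{lem}

\begin{proof}
For $i\ne c$ we have $\gamma_i\le\min\{\eta,1/2\}\le(\eta/2)^{1/2}$. Thus $\sum_i\gamma_i(1-\gamma_i^\delta)\ge\eta(1-(\eta/2)^{\delta/2})$, which gives the first bound. In the second sum, the two terms involving $\gamma_c$ are each at most $\eta^\rho$. The others contribute at most $\sum_{i\ne c}\gamma_i^{2\rho}\le\eta^{2\rho}$.
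\end{proof}

\section{Reduction to smooth denominators}\label{sec:rough}

In this section we deduce Proposition \ref{prop:mean} from the following statement.

\begin{prop}[Smooth denominators]\label{prop:smooth}
Let $\CS$ be a finite non-empty set of smooth integers, and let $M=M(\CS)$.
\begin{enumerate}
\item If $1/L\le\delta\ll1/L$ and $|a|\le\un_\CS$, then $\sum_{s\ \mathrm{smooth}}|F_a(s)|^2s^{2\delta-1}\le L^{O(1)}M^{1+2\delta}$.
\item If $M\le e^\Lambda x$, then $V_1(\CS;x)\ll K(\CS)(\log L)^5M$ and $V_{J_0}(\CS;x)\ll L^{-9}M$.
\end{enumerate}
\end{prop}

Let $C_0$ be a large absolute constant, and put $\sigma=C_0/L$ and $\rho=(1+\sigma)/2$. Then
\begin{equation}\label{eq:tail}
\sum_{p>P}p^{-1-\sigma}\ll e^{-C_0}.
\end{equation}
For rough $u,w$, define $\kappa_{u,w}$ by $c_u(n)c_w(n)=\sum_{m\mid n}\kappa_{u,w}(m)$. It is supported on divisors of $uw$. Set
\[
h(u,w)=(\phi(u)\phi(w))^{-\rho}\sum_m|\kappa_{u,w}(m)|m^{\sigma-1},
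\]
which is a product of local factors. For $0\le i<j$ we have
\begin{align*}
c_{p^i}(n)c_{p^j}(n)&=\phi(p^i)\big(p^j\un_{p^j\mid n}-p^{j-1}\un_{p^{j-1}\mid n}\big),\\
c_{p^j}(n)^2&=p^{2j-2}\un_{p^{j-1}\mid n}+(p^{2j}-2p^{2j-1})\un_{p^j\mid n}.
\end{align*}
Hence $h(1,1)=1$ and, for $p>P$,
\begin{equation}\label{eq:local}
\begin{aligned}
h(p^j,p^j)&\le(1-1/p)^{2-2\rho}(1+2p^{-1-\sigma})\le1&&(j\ge1),\\
h(p^i,p^j)&\le(1+O(p^{-\sigma}))\,p^{-(1-\rho)|i-j|}&&(i\ne j).
\end{aligned}
\end{equation}

\begin{lem}[Bilinear bound over rough integers]\label{lem:rough}
Let $(X_u)$ and $(Y_w)$ be positive numbers indexed by finite sets of rough integers. Put $x_u=\phi(u)X_u$ and $y_w=\phi(w)Y_w$. Then
\[
\Sigma:=\sum_{u,w}h(u,w)(x_uy_w)^\rho\min\Big\{\frac{X_u}{Y_w},\frac{Y_w}{X_u}\Big\}^{1/\Lambda}\ll(\log L)^2\Big(\sum_ux_u\sum_wy_w\Big)^\rho .
\]
\end{lem}

\begin{proof}
Suppose that the bound fails with implied constant $C$. Choose a counterexample in which as few primes as possible divide the indices. We shall bound $C$.

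\smallskip\noindent\emph{Step 1: Concentration at each prime.}
Let $p$ divide some index. Let $\alpha_i$ be the proportion of $\sum x_u$ coming from $v_p(u)=i$, and define $\beta_j$ likewise for $\sum y_w$. Let $m_{i,j}$ be the proportion of $\Sigma$ coming from $v_p(u)=i$, $v_p(w)=j$. With $\gamma_i=(\alpha_i+\beta_i)/2$, minimality and \eqref{eq:local} give
\[
m_{i,j}\le h(p^i,p^j)(\alpha_i\beta_j)^\rho\ll p^{-(1-\rho)|i-j|}(\gamma_i\gamma_j)^\rho,\qquad m_{i,i}\le\gamma_i^{2\rho}.
\]
Let $\gamma_c=1-\eta$ be the largest term, where $c=c(p)$. As $\sum m_{i,j}=1$, Lemma \ref{lem:vector} yields
\[
\eta\min\{1,\sigma\log(2/\eta)\}\ll p^{\rho-1}\eta^\rho .
\]
This first gives $\eta\ll L^3/p$, so $\eta\le p^{-1/2}$. The minimum then equals $1$, and so $\eta\ll1/p$. Consequently
\[
\sum_{|i-c|+|j-c|\ge2}m_{i,j}\ll\eta^{2\rho}+p^{2\rho-2}\eta^\rho\ll p^{-1-\sigma},
\]
with a constant independent of $C_0$.

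Let $N=\prod p^{c(p)}$. By \eqref{eq:tail}, if $C_0$ is large then at least half of $\Sigma$ comes from pairs $u=Nk/v$, $w=Nk'/v'$ with $kvk'v'$ square-free and $vv'\mid N$. For these pairs \eqref{eq:local} gives $h(u,w)\ll t(u)t(w)$, where
\[
t(Nk/v)=g(kv)\Big(\frac{\phi(N)}{Nkv}\Big)^{1-\rho},\qquad g(n)=\prod_{p\mid n}(1+C_1p^{-\sigma}),
\]
and $C_1$ is absolute. We put $t(u)=0$ if $u$ is not of this form.

\smallskip\noindent\emph{Step 2: One range of values of $X_u$.}
For $l\in\Z$, let $A_l$ be the sum of the $x_u$ with $P^l\le X_u<P^{l+1}$. We claim that
\begin{equation}\label{eq:range}
\sum_{P^l\le X_u<P^{l+1}}t(u)x_u^\rho\ll A_l^\rho .
\end{equation}
Fix $v$. For the $k$ that occur, write $x_{Nk/v}=\phi(N/v)P^lm_k$, so that $\phi(k)\le m_k\le Pk$. Let $T=\sum m_k$.

The sum of $1/k$ over the rough $k$ in any interval $[z,Pz)$ is $O(1)$, as one sees on multiplying it by $\sum_{s\le P}1/s$. Also $g(k)^6k/\phi(k)=\sum_{d\mid k}g_1(d)$, where $g_1\ge0$ and $\sum_{d\text{ rough}}g_1(d)/d\ll1$ by \eqref{eq:tail}. So the sum of $g(k)^6/\phi(k)$ over such an interval is $O(1)$. For $b\ge0$, summing over those $k\in[P^b,P^{b+1})$ that occur, we therefore have
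\[
\sum\frac{g(k)^3}k\ll\Big(\sum\frac{\phi(k)}{k^2}\Big)^{1/2}\ll\min\{1,TP^{-2b}\}^{1/2},\qquad\sum m_k\le\min\{T,P^{2b+3}\}.
\]
Since $1/(1-\rho)\le3$, H\"older's inequality gives
\[
\sum_kg(k)k^{\rho-1}m_k^\rho\ll\sum_{b\ge0}\min\{T,P^{2b+3}\}^\rho\min\{1,TP^{-2b}\}^{(1-\rho)/2}\ll T^\rho .
\]
Now \eqref{eq:range} follows from H\"older's inequality in $v$, because \eqref{eq:tail} shows that $\sum_{v\mid N}\mu^2(v)g(v)^3/v\ll N/\phi(N)$.

Define $A'_l$ in the same way from the $y_w$. Since $2\rho\ge1$, we conclude that
\[
\Sigma\ll\sum_{l,l'}(A_lA'_{l'})^\rho e^{-|l-l'|L/\Lambda}\ll\frac\Lambda L\Big(\sum_lA_l\sum_{l'}A'_{l'}\Big)^\rho .
\]
The implied constant does not depend on $C$, so $C\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean} assuming Proposition \ref{prop:smooth}]
Let $(J,H)$ be either of the pairs $(1,K(\CS)(\log L)^5)$ and $(J_0,L^{-9})$. For $z>0$ define
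\begin{align*}
B_{z,I}(a,b)&=\frac1z\sum_{n\in zI}F_a(n)\overline{F_b(n)}-|I|\sum_q\phi(q)a(q)\overline{b(q)},\\
B(\CT,\CT';z)&=\frac1J\sum_{h=1}^J\ \sup_{|a|\le\un_\CT,\ |b|\le\un_{\CT'}}|B_{z,I_h}(a,b)| .
\end{align*}
Let $\CT,\CT'$ be sets of smooth integers with $K(\CT),K(\CT')\le K(\CS)$. Put $X=M(\CT)/z$ and $Y=M(\CT')/z$, and suppose that $X\le Y$. We claim that, for every $z>0$,
\begin{equation}\label{eq:bilinear}
\beta:=\frac{B(\CT,\CT';z)}{(M(\CT)M(\CT'))^{1/2}}\ll H(XY)^{\sigma/2}(X/Y)^{1/\Lambda}.
\end{equation}
We use three estimates:
\begin{equation}\label{eq:three}
\beta\ll H\ \text{ if }Y\le e^\Lambda,\qquad\beta\ll L^4(XY)^{1/2},\qquad\beta\le L^{O(1)}X^\delta\ \text{ if }1/L\le\delta\le2\sigma .
\end{equation}
The first follows from Cauchy-Schwarz and Proposition \ref{prop:smooth}(b). For the second, expand the Ramanujan sums and count multiples with an error $O(1)$. The main terms cancel by orthogonality, and $\sum_{d\mid q}d\ll L^2\phi(q)$ for smooth $q$.

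For the third, note that $F_a(n)$ depends only on the smooth part $s$ of $n$. Computing the mean value of $F_a\overline{F_b}$ in two ways gives $\sum_q\phi(q)a(q)\overline{b(q)}=\varpi\sum_sF_a(s)\overline{F_b(s)}/s$. Hence
\[
B_{z,I}(a,b)=\sum_{s\text{ smooth}}\frac{F_a(s)\overline{F_b(s)}}s\Big(\frac sz\,\#\{u\in(z/s)I:u\text{ rough}\}-\varpi|I|\Big).
\]
By M\"obius inversion, the bracket is
\[
\ll\frac sz\sum_{d\text{ smooth}}\mu^2(d)\min\Big\{1,\frac z{sd}\Big\}\le\Big(\frac sz\Big)^\delta\prod_{p\le P}(1+p^{\delta-1})\le L^{O(1)}\Big(\frac sz\Big)^\delta .
\]
Now apply Cauchy-Schwarz, using Proposition \ref{prop:smooth}(a) for $a$ and the bound $\sum_s|F_b(s)|^2/s\le M(\CT')/\varpi$. This proves \eqref{eq:three}.

If $X\le e^{-\Lambda}$ or $Y\ge e^\Lambda$, then \eqref{eq:bilinear} follows from the third estimate and the respective identities
\[
X^{2\sigma}=(XY)^{\sigma/2}(X/Y)^{\sigma/2}X^\sigma,\qquad X^{3\sigma/4}=(XY)^{\sigma/2}(X/Y)^{\sigma/4}Y^{-\sigma/4}.
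\]
Otherwise $(X/Y)^{1/\Lambda}\gg1$. We then use the first estimate if $XY\ge1/P$, and the second if $XY<1/P$. This proves \eqref{eq:bilinear}.

For rough $u$, let $\CS_u=\{s\text{ smooth}:su\in\CS\}$, and put $a_u(s)=a(su)$ for smooth $s$. We have $c_{su}=c_sc_u$, and $c_s(mn)=c_s(n)$ for rough $m$. Moreover $\sum_m\kappa_{u,w}(m)/m=\un_{u=w}\phi(u)$. Therefore
\[
B_{x,I}(a,b)=\sum_{u,w}\sum_m\frac{\kappa_{u,w}(m)}mB_{x/m,I}(a_u,b_w).
\]
Insert \eqref{eq:bilinear}, and apply Lemma \ref{lem:rough} with $X_u=Y_u=M(\CS_u)$ for the non-empty $\CS_u$. We obtain
\[
B(\CS,\CS;x)\ll H(\log L)^2x^{-\sigma}M(\CS)^{1+\sigma}\ll H(\log L)^2M(\CS).
\]
Since $V_J(\CS;x)\le B(\CS,\CS;x)+M(\CS)/J$, the proposition follows.
\end{proof}

It remains to prove Proposition \ref{prop:smooth}.

\section{Reduction of Proposition \ref{prop:smooth} to two operator estimates}\label{sec:U}

Let $\Gamma$ be the group of positive rationals generated by the primes $p\le P$. Its dual is the torus of all $z=(z_p)_{p\le P}$ with $|z_p|=1$, which we equip with Haar probability measure. Write
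\[
z(\xi)=\prod_pz_p^{v_p(\xi)},\qquad\hat f(z)=\sum_{\xi\in\Gamma}f(\xi)z(\xi),\qquad z^t=(z_pp^{it})_{p\le P}.
\]
A bounded function $H=\sum_\tau H[\tau]z(\tau)$ on the torus acts on $\ell^2(\Gamma)$ by $\widehat{Hf}=H\hat f$. We also put $D_tf(\xi)=\xi^{it}f(\xi)$, so that $\widehat{D_tf}(z)=\hat f(z^t)$. Unmarked norms are Hilbert space norms or operator norms. The unitary operator we need is
\[
U(z)=\prod_{p\le P}\frac{1-\bar z_p/\sqrt p}{1-z_p/\sqrt p}=\sum_{k,m\text{ smooth}}\frac{\mu(k)}{\sqrt{km}}\,z(m/k).
\]
For $a$ supported on smooth integers, let $f_a(\xi)=\sqrt\xi\,a(\num(\xi))$. Then
\[
Uf_a(\xi)=\frac1{\sqrt\xi}\sum_{\substack{d\in\Gamma\\ \xi/d\in\N}}d\sum_{k\text{ smooth}}\mu(k)a(\num(dk)).
\]
If $v_p(d)<0$, the terms $k$ and $kp$ of the inner sum cancel for $p\nmid k$. So only integers $d$ contribute, and
\begin{equation}\label{eq:UF}
Uf_a(s)=F_a(s)/\sqrt s\qquad\text{for smooth }s .
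\end{equation}

For $\CX\subset\Gamma$ let $m(\CX)=\sum_{\xi\in\CX}\xi$. We say that $f$ is \emph{carried by} $\CX$ if $|f(\xi)|\le\sqrt\xi\,\un_\CX(\xi)$ for all $\xi$. In that case $\|f\|^2\le m(\CX)$. Put $d_0=\lfloor L^{1/3}\log L\rfloor$.

\begin{prop}[One dyadic interval]\label{prop:wide}
Let $f$ be carried by $\CX$, where $\#\CX\le e^{4\Lambda}$. Let $1\le d\le d_0$ be an integer. If $d<d_0$, assume that $\Omega(\xi)\le d/2$ for all $\xi\in\CX$. Then, for all $x>0$,
\[
\|\un_{(x,2x]}Uf\|^2\ll\frac{d(\log L)^3}L\,m(\CX).
\]
\end{prop}

\begin{prop}[Many short intervals]\label{prop:thin}
Let $J=J_0$, and let $f_1,\dots,f_J$ be carried by $\CX$, where $\#\CX\le e^{4\Lambda}$. Then, for all $x>0$,
\[
\sum_{h=1}^J\|\un_{xI_h}Uf_h\|^2\ll JL^{-10}m(\CX).
\]
\end{prop}

To pass to a set $\CX$ of this size we need the following lemma.

\begin{lem}[Exponential moments]\label{lem:exp}
Let $0<\delta\le1$, $r=2/(1+\delta)$ and $f\in\ell^r(\Gamma)$. If $\beta_p\ll p^{-1/2}$ are complex numbers, then
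\[
\int|\hat f(z)|^2\exp\Big(\operatorname{Re}\sum_{p\le P}\beta_pz_p\Big)\dee z\le e^{O(S)}\|f\|_r^2,
\]
where
\[
S=\sum_{p\le P}|\beta_p|^2\Big(1+\frac1{\delta\log p}+\frac{\un_{p\le\delta^{-4}}}\delta\Big).
\]
\end{lem}

\begin{proof}
Since $r\le2$, Minkowski's inequality shows that bounds for operators from $\ell^r$ to $L^2$ multiply under tensor products. It is therefore enough to treat a single prime. Normalize $\|f\|_r=1$, and apply Lemma \ref{lem:vector} to $\gamma_i=|f(p^i)|^r$. As $e^{\operatorname{Re}\beta_pz}=1+\operatorname{Re}\beta_pz+O(|\beta_p|^2)$, the integral is at most
\[
1+O(|\beta_p|^2)+\big(3|\beta_p|\eta^{1/2}-c\eta\min\{1,\delta\log(2/\eta)\}\big)
\]
for an absolute $c>0$. The bracket is always at most $O(|\beta_p|^2/\delta)$. If it is positive and $p>\delta^{-4}$, then $\eta\ll|\beta_p|^2/\delta^2\ll p^{-1/2}$, so $\log(2/\eta)\gg\log p$. The bracket is then at most $O(|\beta_p|^2/\min\{1,\delta\log p\})$.
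\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth} assuming Propositions \ref{prop:wide} and \ref{prop:thin}]
Let $1/L\le\delta\ll1/L$. We have $\xi^\delta Uf=U_\delta(\xi^\delta f)$, where $U_\delta[\tau]=\tau^\delta U[\tau]$, and
\[
|U_\delta(z)|^2=\prod_{p\le P}\Big|\frac{1-\bar z_pp^{-1/2-\delta}}{1-z_pp^{-1/2+\delta}}\Big|^2\le L^{O(1)}\exp\Big(\operatorname{Re}\sum_{p\le P}\frac{2(p^\delta-p^{-\delta})}{\sqrt p}z_p\Big).
\]
Lemma \ref{lem:exp} applies with $\beta_p\ll\delta(\log p)/\sqrt p$ and $S\ll1$. So, if $f$ is carried by $\CY$, then
\begin{equation}\label{eq:weighted}
\|\xi^\delta Uf\|^2\le L^{O(1)}\|\xi^\delta f\|_r^2\le L^{O(1)}m(\CY)^{1+\delta}(\sup\CY)^\delta .
\end{equation}
If $|a|\le\un_\CS$, then $f_a$ is carried by $\CX_0=\{\xi:\num(\xi)\in\CS\}$. Summing over the denominators gives $m(\CX_0)=M/\varpi\asymp LM$. Since $\sup\CX_0\le m(\CX_0)$, part (a) follows from \eqref{eq:UF} and \eqref{eq:weighted}.

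For (b), let $J\in\{1,J_0\}$, and write $n=su$ with $s$ smooth and $u$ rough. If $(x/s)I_h$ contains a rough $u>1$, then its length exceeds $\sqrt P$. By the upper bound sieve it then contains $O(x/(sJL))$ rough integers. Separating $u=1$ from $u>1$ and using \eqref{eq:UF}, we get
\begin{equation}\label{eq:toU}
\frac1x\sum_{n\in xI_h}|F_a(n)|^2\ll\|\un_{xI_h}Uf_a\|^2+\frac MJ .
\end{equation}

We discard two parts of $\CX_0$. The first consists of the $\xi\le Me^{-3\Lambda}$. By \eqref{eq:weighted} with $\delta=1/L$, it contributes at most $L^{O(1)}M(M/x)^{2\delta}e^{-3\delta\Lambda}\le L^{-9}M$ to \eqref{eq:toU}. The second consists of the $\xi$ whose denominator $v$ has $\Omega(v)>(\log L)^2$. Its $m$-measure is at most $L^{-9}M$, because $\sum_{v\text{ smooth}}(3/2)^{\Omega(v)}/v\le L^{O(1)}$.

The remaining set $\CX$ has $\#\CX\le e^{3\Lambda}/\varpi\le e^{4\Lambda}$. The bound for $V_{J_0}$ now follows from Proposition \ref{prop:thin}. The bound for $V_1$ follows from Proposition \ref{prop:wide}, with $d=d_0$ if $K(\CS)=L^{1/3}$ and $d=\lceil2K(\CS)+2(\log L)^2\rceil$ otherwise.
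\end{proof}

\section{Preparatory lemmas on tensor products}\label{sec:tensor}

Let $y=L^{30}$ and $\CP=\{p:y<p\le P\}$. We work in spaces $\bigotimes_{p\in\CP}\ell^2(Z)\otimes\CH_0$, where $Z$ is $\Z$ or $\Z_{\ge0}$ and $\CH_0$ is a Hilbert space. The standard basis of $\ell^2(Z)$ is $(e_j)$. A vector is \emph{sparse} if it is supported on points $(j_p)\in Z^\CP$ with at most $L^{10}$ non-zero coordinates.

\begin{lem}[Replacing local factors]\label{lem:replace}
Let $T_0$ be a contraction on $\CH_0$. For $p\in\CP$, let $T_p,T_p'$ be contractions on $\ell^2(Z)$ whose difference $A_p$ satisfies
\[
\|A_p\|\ll p^{-1/2},\qquad\|A_pe_0\|+\|A_p^*e_0\|\ll p^{-1},\qquad\langle A_pe_0,e_0\rangle\ll p^{-3/2}.
\]
Then, for sparse $g$,
\[
\Big\langle\Big(\bigotimes_pT_p\otimes T_0\Big)g,g\Big\rangle=\Big\langle\Big(\bigotimes_pT'_p\otimes T_0\Big)g,g\Big\rangle+O(L^{-5}\|g\|^2).
\]
\end{lem}

\begin{proof}
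Replace one factor at a time. If $g_p$ is the part of $g$ on which $j_p\ne0$, then the change at $p$ is
\[
\ll p^{-3/2}\|g\|^2+p^{-1}\|g\|\|g_p\|+p^{-1/2}\|g_p\|^2\ll p^{-3/2}\|g\|^2+p^{-1/2}\|g_p\|^2 .
\]
Sum this over $p>y$, using $\sum_p\|g_p\|^2\le L^{10}\|g\|^2$.
\end{proof}

Now take $Z=\Z_{\ge0}$. Let $R_p$ rotate the plane of $e_0,e_1$ through the angle $p^{-1/2}$, from $e_0$ towards $e_1$, and fix the other $e_j$. Let $R=\bigotimes_{p\in\CP}R_p$, and let $E$ be multiplication by $\sum_{p\in\CP}j_p\log p$.

\begin{lem}[Anticommutation bound]\label{lem:anti}
Let $(\log L)^2\le W\le L$, and let $(G'_t)_{t\in\R}$ be a strongly continuous unitary group on $\CH_0$. If $g$ is sparse and supported where $E_0\le E\le E_0+W$, then
\[
\big\|\E_{|t|\le1/W}(e^{itE}R\otimes G'_t)g\big\|^2\ll\frac{W\log L}L\|g\|^2 .
\]
\end{lem}

\begin{proof}
Put $A_t=e^{itE}Re^{-itE}\otimes G'_t$. The vector to be estimated is $\E_tA_te^{itE}g$. Expand $e^{it(E-E_0)}$ as a power series in $(tW)\cdot(E-E_0)/W$. We see that it suffices to prove
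\[
\Sigma:=\sup_{|\theta|\le1}\|\E_t\theta(t)A_tg\|^2\ll\frac{W\log L}L
\]
for every sparse unit vector $g$, where $\theta$ runs over measurable functions.

Let $R_{p,t}$ be the factor of $A_t$ at $p$. It is the identity plus $O(p^{-1/2})$, so $R_{p,t}R_{p,t'}^*-R_{p,t'}^*R_{p,t}$ has norm $O(1/p)$. With $\tau=t-t'$, a direct computation gives
\[
\langle R_{p,t}R_{p,t'}^*e_0,e_0\rangle=1+\frac{p^{-i\tau}-1}p+O(p^{-2}),\qquad
\langle R_{p,t'}^*R_{p,t}e_0,e_0\rangle=1+\frac{p^{i\tau}-1}p+O(p^{-2}).
\]
So Lemma \ref{lem:replace} applies to $R_{p,t}R_{p,t'}^*$ and $e^{-2i\sin(\tau\log p)/p}R_{p,t'}^*R_{p,t}$. It gives
\begin{equation}\label{eq:commute}
\langle A_tA_{t'}^*g,g\rangle=e^{-2i\vartheta(\tau)}\langle A_tg,A_{t'}g\rangle+O(L^{-5}),\qquad\vartheta(\tau)=\sum_{p\in\CP}\frac{\sin(\tau\log p)}p .
\end{equation}

Write $\vartheta(\tau)=\int_0^L\sin(\tau u)\dee u/u-\vartheta_0(\tau)$. The prime number theorem gives $\sum_{p\le e^u}(\log p)/p=u+c+O((1+u)^{-2})$. By partial summation, $\vartheta_0'(\tau)\ll\log y$ for $|\tau|\le1$. Also $\vartheta_0(0)=0$. Since $\int_0^\infty\sin u\dee u/u=\pi/2$,
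\begin{equation}\label{eq:sign}
e^{-2i\vartheta(\tau)}=-e^{2i\vartheta_0(\tau)}+O\big(1/(1+|\tau|L)\big).
\end{equation}
Fix a smooth compactly supported $\chi$ equal to $1$ on $[-2,2]$, and let $b(\tau)=\chi(W\tau)(e^{2i\vartheta_0(\tau)}-1)$. Then $b(\tau)=\int\nu(u)e^{i\tau u}\dee u$, where
\[
\|\nu\|_1\ll(\|b\|_2\|b'\|_2)^{1/2}\ll(\log y)/W .
\]
In particular $\|\nu\|_1\le1/2$.

Multiply \eqref{eq:commute} by $\theta(t)\overline{\theta(t')}$ and average over $t,t'$. The error in \eqref{eq:sign} has mean $O(W(\log L)/L)$. Hence
\[
\|\E_t\overline{\theta(t)}A_t^*g\|^2+\|\E_t\theta(t)A_tg\|^2=-\int\nu(u)\|\E_t\theta(t)e^{itu}A_tg\|^2\dee u+O\Big(\frac{W\log L}L\Big).
\]
Dropping the first term gives $\Sigma\le\Sigma/2+O(W(\log L)/L)$. As $\Sigma\le1$, the lemma follows.
\end{proof}

\section{Proof of Proposition \ref{prop:wide}}\label{sec:wide}

Let $W=d(\log L)^2$, and define the positive quadratic form
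\[
\CQ(f)=\big\|\E_{|t|\le1/W}\,x^{-it}D_tUf\big\|^2 .
\]
Then $\|\un_{(x,2x]}Uf\|^2\ll\CQ(f)\le\|f\|^2$. The associated sesquilinear form $\CQ(f,f')$ is an average of $x^{-it}\langle G_tf,f'\rangle$ over $|t|\le2/W$, where $G_t=U^{-1}D_tU$. We shall prove that
\begin{equation}\label{eq:goal}
\CQ(f)\ll\frac{W\log L}L\,m(\CX).
\end{equation}

\medskip\noindent\emph{Stage 1: Finding a centre.}
Suppose that $\CY\subseteq\CX$ and $p\in\CP$, and that no value of $v_p$ accounts for a proportion $1-L^6/p$ of $m(\CY)$. Grouping the values of $v_p$ into two classes, we can split $\CY=\CY_1\sqcup\CY_2$ with $m(\CY_i)\ge L^6m(\CY)/p$ for $i=1,2$. The operator $G_t$ is a tensor product of unitary operators, and its factor at $p$ is diagonal up to $O(p^{-1/2})$. Therefore
\[
\CQ(f\un_{\CY_1},f\un_{\CY_2})\ll p^{-1/2}\big(m(\CY_1)m(\CY_2)\big)^{1/2}\le L^{-3}\min_im(\CY_i).
\]
Starting from $\CX$, split for as long as this is possible. Charge each error to the part with fewer elements. An element lies in that part at most $\log_2\#\CX\ll\Lambda$ times, so the errors total $O(m(\CX)/L)$.

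It is thus enough to prove \eqref{eq:goal} for each final part $\CY$. Such a part has a centre $\xi_0\in\Gamma$ for which the $m$-weighted mean of $\#\{p\in\CP:v_p(\xi/\xi_0)\ne0\}$ is at most $L^7$. The $\xi$ for which this number exceeds $L^{10}$ have measure at most $L^{-3}m(\CY)$, and can be discarded. So we may assume that
\begin{equation}\label{eq:sparse}
\#\{p\in\CP:v_p(\xi/\xi_0)\ne0\}\le L^{10}\qquad\text{for all }\xi\in\CX .
\end{equation}
Put
\[
E(\xi)=\sum_{p\in\CP}\max\{v_p(\xi/\xi_0),0\}\log p ,
\]
and let $f_l$ be the part of $f$ on which $lW\le E(\xi)<(l+1)W$. By Cauchy-Schwarz,
\begin{equation}\label{eq:split}
\CQ(f)\le3\sum_l\CQ(f_l)+\Big|\sum_{|l-l'|\ge2}\CQ(f_l,f_{l'})\Big| .
\end{equation}

\medskip\noindent\emph{Stage 2: The diagonal terms.}
Identify $\ell^2(\Gamma)$ with $\bigotimes_{p\le P}\ell^2(\Z)$ through the coordinates $v_p(\xi/\xi_0)$. Then $G_t=\xi_0^{it}\bigotimes_pG_{p,t}$, where $G_{p,t}=U_p^{-1}D_{p,t}U_p$ and $D_{p,t}e_j=p^{ijt}e_j$. For $p\in\CP$, define an isometry
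\[
\iota:\ell^2(\Z)\to\ell^2(\Z_{\ge0})\otimes\ell^2(\Z_{\ge0}),\qquad\iota e_j=e_{\max\{j,0\}}\otimes e_{\max\{-j,0\}},
\]
and let
\[
\widetilde G_{p,t}=R_p^{-1}D_{p,t}R_p\otimes R_pD_{p,-t}R_p^{-1}.
\]
Note that $(D_{p,t}\otimes D_{p,-t})\iota=\iota D_{p,t}$. Expanding in powers of $p^{-1/2}$, we find that both $T=G_{p,t}$ and $T=\iota^*\widetilde G_{p,t}\iota$ satisfy
\begin{gather*}
T=D_{p,t}+O(p^{-1/2}),\qquad Te_0=e_0+\frac{(p^{it}-1)e_1-(p^{-it}-1)e_{-1}}{\sqrt p}+O(p^{-1}),\\
\langle Te_0,e_0\rangle=1+\frac{p^{it}+p^{-it}-2}p+O(p^{-2}).
\end{gather*}
Taking adjoints amounts to replacing $t$ by $-t$. By \eqref{eq:sparse} we may therefore apply Lemma \ref{lem:replace}.

Let $g$ be the image of $f_l$ under all the maps $\iota$. Let $\CH_0$ be the product of the second tensor factors and of the spaces at the primes $p\le y$. We obtain
\[
x^{-it}\langle G_tf_l,f_l\rangle=\langle(R^{-1}e^{itE}R\otimes G'_t)g,g\rangle+O(L^{-5}\|f_l\|^2)
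\]
for a unitary group $G'_t$ on $\CH_0$, which includes the scalar $(\xi_0/x)^{it}$. Averaging and using Lemma \ref{lem:anti}, we get
\[
\CQ(f_l)=\big\|\E_{|t|\le1/W}(e^{itE}R\otimes G'_t)g\big\|^2+O(L^{-5}\|f_l\|^2)\ll\frac{W\log L}L\|f_l\|^2 .
\]
So the first sum in \eqref{eq:split} is acceptable.

\medskip\noindent\emph{Stage 3: Truncating the operator.}
Fix $|t|\le2/W$. We have $G_t=H_1D_t$, where
\[
H_\omega(z)=\prod_{p\le P}\frac{(1-\omega\bar z_pp^{-1/2-it})(1-\omega z_pp^{-1/2})}{(1-\omega z_pp^{-1/2+it})(1-\omega\bar z_pp^{-1/2})}\qquad(|\omega|\le5/4).
\]
If $d<d_0$, let $H=H_1$. If $d=d_0$, let $H$ be the Taylor polynomial of $H_\omega$ in $\omega$ of degree $d$, evaluated at $\omega=1$. In both cases $H[\xi'/\xi]=0$ for $\xi,\xi'\in\CX$ unless $\Omega(\xi'/\xi)\le d$. The coefficients of $H$ are dominated by those of $\prod_p|1+z_p/\sqrt p|^2|1-z_p/\sqrt p|^{-2}$. Hence, for coprime $k,v$,
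\begin{equation}\label{eq:kernel}
|H[k/v]|\le L^{O(1)}8^{\Omega(kv)}(kv)^{-1/2}.
\end{equation}

We claim that
\begin{equation}\label{eq:trunc}
\|(H_1-H)g\|\le\|g\|/L\qquad\text{for all $g$ supported on }\CX .
\end{equation}
We may suppose that $d=d_0$. Let $\Phi(z)=2\operatorname{Im}\sum_p(p^{it}-1)z_p/\sqrt p$. For $|\omega|=5/4$ we have $|H_\omega|\le L^{O(1)}e^{5|\Phi|/4}$. Cauchy's estimates therefore give
\[
|H_1-H|^2\le L^{O(1)}(4/5)^{2d}(e^{3\Phi}+e^{-3\Phi}).
\]
Apply Lemma \ref{lem:exp} with $\delta=L^{1/3}/\Lambda$ and $\beta_p\ll p^{-1/2}\min\{1,(\log p)/W\}$. Here
\[
S\ll\log L+\frac1{\delta W}+\frac{(\log L)^2}{\delta W^2}\ll L^{1/3},\qquad\|g\|_r^2\le(\#\CX)^\delta\|g\|^2\le e^{4L^{1/3}}\|g\|^2 .
\]
Since $d_0\sim L^{1/3}\log L$, this proves \eqref{eq:trunc}.

A sum over $|l-l'|\ge2$ is the sum over all $l,l'$ minus the sum over $|l-l'|\le1$. Applying \eqref{eq:trunc} to both, we obtain
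\begin{equation}\label{eq:far}
\sum_{|l-l'|\ge2}\langle G_tf_l,f_{l'}\rangle=\sum_{|l-l'|\ge2}\langle HD_tf_l,f_{l'}\rangle+O(m(\CX)/L).
\end{equation}

\medskip\noindent\emph{Stage 4: The distant terms.}
Now we use the pointwise bound on $f$. If $\xi'=\xi k/v$ with $\gcd(k,v)=1$, then $|f(\xi)f(\xi')|(kv)^{-1/2}\le\xi/v$. The pairs on the right of \eqref{eq:far} have $|E(\xi)-E(\xi')|\ge W$. By \eqref{eq:kernel} and symmetry, their total contribution is at most
\begin{equation}\label{eq:rankin}
L^{O(d)}e^{-W}\sum_{\xi\in\CX}\xi\sum_{\substack{\gcd(k,v)=1\\ \Omega(kv)\le d}}\frac{e^{E(\xi)-E(\xi k/v)}}v ,
\end{equation}
where $k,v$ are smooth.

Pass from $\xi$ to $\xi k/v$ in at most $d$ steps, each of which multiplies by a prime factor of $k$ or divides by one of $v$. Give the step from $\xi_1$ to $\xi_2$ the weight $\min\{1,\xi_2/\xi_1\}e^{E(\xi_1)-E(\xi_2)}$. The innermost term of \eqref{eq:rankin} is the product of these weights.

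A step at $p\le y$ has weight at most $1$. A step at $p\in\CP$ has weight $1/p$ if it moves $v_p$ away from $v_p(\xi_0)$, and weight $1$ if it moves $v_p$ towards $v_p(\xi_0)$. Steps of the last kind occur only at the primes counted in \eqref{eq:sparse}. So the steps available at any moment have total weight at most $2y+L^{10}+O(\log L)$, and the inner sum in \eqref{eq:rankin} is at most $L^{O(d)}$.

Since $W=d(\log L)^2$, the quantity \eqref{eq:rankin} is at most $m(\CX)/L$. Averaging over $t$ bounds the second sum in \eqref{eq:split}, and \eqref{eq:goal} follows.\qed

\section{Proof of Proposition \ref{prop:thin}}\label{sec:thin}

Weissler \cite{Weissler} proved that, for $s\ge2$, the map $z^n\mapsto(s-1)^{-|n|/2}z^n$ is a contraction from $L^2$ to $L^s$ of the circle. Taking tensor products, we find that $\|H\|_s\le s^{l/2}\|H\|_2$ if $H$ has degree at most $l$, meaning that $H[\tau]=0$ for $\Omega(\tau)>l$. If $f$ is supported on $\CX$, then $\|\hat f\|_\infty^2\le e^{4\Lambda}\|f\|^2$. So, for such $H$ and $f$, H\"older's inequality with exponent $\Lambda$ gives
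\begin{equation}\label{eq:hyper}
\int|H||\hat f|^2\dee z\ll\Lambda^{l/2}\|H\|_2\|f\|^2 .
\end{equation}

In this section let $\Phi=2\operatorname{Im}\sum_pz_p/\sqrt p$ and $\Phi^+=2\operatorname{Re}\sum_pz_p/\sqrt p$. Both have $L^s$ norm $O(\sqrt{s\log L})$. We have $U=e^{i\Phi}U'$, where
\[
U'=\exp\Big(\sum_{p\le P}\sum_{j\ge2}\frac{z_p^j-\bar z_p^j}{jp^{j/2}}\Big),\qquad|U'|=1,\qquad\sum_\tau|U'[\tau]|\ll L .
\]
Let $n=\lceil C\log L\rceil$ with $C$ a large constant, and put $T=U'\sum_{l<n}(i\Phi)^l/l!$. Then $|U-T|\le|\Phi|^n/n!$.

Let $f^+=\sqrt\xi\,\un_\CX$. All the functions $|Tf_h|$ are bounded pointwise by a single function, namely the convolution of $|U'[\cdot]|$ with $\sum_{l<n}(\Phi^+)^lf^+$. The intervals $xI_h$ are disjoint, so \eqref{eq:hyper} gives
\[
\sum_h\|\un_{xI_h}Tf_h\|^2\le L^{O(n)}m(\CX)\le JL^{-10}m(\CX).
\]

To treat $U-T$, choose $x_h\in xI_h$. For any $g$ we have $\|\un_{xI_h}g\|\ll\|\E_{|t|\le J}x_h^{-it}D_tg\|$. Take $g=(U-T)f_h$, pass to the torus and apply Cauchy-Schwarz in $t$. By the invariance of Haar measure,
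\[
\|\un_{xI_h}(U-T)f_h\|^2\ll\int H|\hat f_h|^2\dee z,\qquad H(z)=\frac1{n!^2}\E_{|t|,|t'|\le J}\Phi(z^{t-t'})^{2n}.
\]
The constant term is $H[1]=\|\Phi\|_{2n}^{2n}/n!^2\le(O(\log L)/n)^n\le L^{-10}$, if $C$ is large. For the other terms, compare $\Phi^{2n}/(2n)!$ coefficientwise with $e^{\Phi^+}$. For coprime $k\ne v$ this gives
\[
H[k/v]\ll\frac{4^nL}{\sqrt{kv}}\min\big\{1,(J\log(k/v))^{-2}\big\}.
\]
Comparison with an integral shows that $\sum_{k>v}k^{-1}\min\{1,(J\log(k/v))^{-4}\}\ll1/J$. Also $\sum_{v\text{ smooth}}1/v\ll L$. Hence $\|H-H[1]\|_2^2\ll16^nL^3/J$. By \eqref{eq:hyper},
\[
\int H|\hat f_h|^2\dee z\le\big(L^{-10}+L^{O(n)}J^{-1/2}\big)m(\CX)\ll L^{-10}m(\CX).
\]
Summing over $h$ proves the proposition.\qed

\medskip

Theorem \ref{thm:var}(a) is now proved, and with it Theorems \ref{thm:main} and \ref{thm:tame}(a).

\section{Proof of Theorem \ref{thm:tame}(b)}\label{sec:lower}

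In this section $\|x\|$ is the distance from $x$ to the nearest integer. We first order some events $\|n\alpha\|\le1/4$ so that \eqref{eq:RM} is nearly attained. We then realize that order by the sizes of reduced denominators.

The first step orders frequencies by their direction. In the real plane this idea appears in Karagulyan's work \cite{Kar} on rearranged trigonometric systems, which rests on an example of Demeter. We use directions modulo many primes.

\begin{lem}[A badly ordered system]\label{lem:order}
For $\bn\in\N^2$ and $(\beta,\theta)\in(\R/\Z)\times(\R/\Z)^2$, let $Y_\bn=\un_{\|\beta+\bn\cdot\theta\|\le1/4}-1/2$. For every large $j$ there are distinct $\bn_1,\dots,\bn_{2^j}\in\N^2$ such that
\begin{equation}\label{eq:large}
\max_k\Big|\sum_{i\le k}Y_{\bn_i}\Big|\gg2^{j/2}(j/\log j)^{3/2}
\end{equation}
on a set of measure $\gg1/(j\log j)$.
\end{lem}

\begin{proof}
Let $H=\lfloor j/\log j\rfloor$. Choose distinct primes $p_1,\dots,p_m>j$, with $m\asymp j/\log j$, whose product $R$ satisfies $2^{j-2}\le HR^2\le2^j$. For this, take $\lfloor j/(10\log j)\rfloor$ primes in $(j,2j]$, and one more by Bertrand's postulate.

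Number the lines through the origin in $\mathbb F_{p_l}^2$ by $0,\dots,p_l$, and put $\zeta_l=e(1/(p_l+1))$. Let $\CN$ be the set of integer points of $[1,R]\times[1,HR]$ that are non-zero modulo each $p_l$. For $\bn\in\CN$, let $i_l(\bn)$ be the number of its line modulo $p_l$. Order $\CN$ lexicographically by $(i_1,\dots,i_m)$, breaking ties arbitrarily.

Let $\by\in[1,R]^2$ be an integer point that is non-zero modulo each $p_l$, and let $k_l$ be the number of the line orthogonal to $\by$ modulo $p_l$. The sum of $e(\bn\cdot\by/R)$ over the $\bn\in\CN$ with given $(i_1,\dots,i_m)$ equals $H\prod_l(p_l\un_{i_l=k_l}-1)$. Let $\CN(\by)$ be the initial segment on which $(i_l)$ strictly precedes $(k_l)$. Splitting it according to the first $l$ with $i_l\ne k_l$, we find
\[
\sum_{\bn\in\CN(\by)}e\Big(\frac{\bn\cdot\by}R\Big)\prod_l\zeta_l^{i_l(\bn)-k_l}=HR\sum_{l=1}^m\frac{1-\zeta_l^{-k_l}}{p_l(1-\zeta_l)}\prod_{l'<l}\Big(1-\frac1{p_{l'}}\Big).
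\]
The mean of $\zeta_l^{-k_l}$ over $\by$ is $0$. Also $p_l(1-\zeta_l)=-2\pi i+o(1)$ and $\sum1/p_l=o(1)$. So the mean of the right side has modulus $\gg mHR$.

Let $\CB$ be the set of all $\theta=(\by+\mathbf u)/R$ with $\mathbf u\in[0,\frac1{10}]\times[0,\frac1{10H}]$. It has measure $\asymp1/H$. For $\bn\in\CN$, the number $w(\bn)=\E_{\mathbf u}e(\bn\cdot\mathbf u/R)$ has real part at least $1/4$. Given coefficients $b(\bn)$, let $S_b$ be the largest modulus of a partial sum of $\sum_{\bn\in\CN}b(\bn)Y_\bn$. Since $\int_0^1Y_\bn e(-\beta)\dee\beta=e(\bn\cdot\theta)/\pi$, the choice $b(\bn)=w(\bn)^{-1}\prod_l\zeta_l^{i_l(\bn)}$ gives
\[
\int_\CB\int_0^1S_b\dee\beta\dee\theta\gg mR .
\]
The left side is a seminorm in $b$, and $|b|\le4$. Splitting $b$ into four non-negative parts and using convexity, we obtain the same bound for some $b$ with values in $\{0,1\}$.

The $Y_\bn$ are pairwise orthogonal, so \eqref{eq:RM} gives $\iint S_b^2\ll2^jj^2$. By Cauchy-Schwarz, for a small constant $c>0$ the set where $S_b\ge cmHR$ has measure $\gg(mR)^2/(2^jj^2)\asymp1/(j\log j)$. Finally, $mHR\asymp2^{j/2}(j/\log j)^{3/2}$. List the support of $b$ in order, and append further points to reach $2^j$ terms.
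\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}(b)]
We define $\psi$ in successive blocks, one for each large $j$, and set it equal to $0$ elsewhere. Take the vectors $\bn_i$ of Lemma \ref{lem:order}, and let $\Pi=\prod_{p\le4^j}p$. Make the following choices in turn.
\begin{enumerate}
\item Choose multiples $d_1,d_2$ of $\Pi$ with $d_1$ and $d_2/d_1$ large. The numbers $h_i=\bn_i\cdot(d_1,d_2)$ are then distinct.
\item Put $W_{2^j+1}=1$. For $i=2^j,\dots,1$, choose a square-free $W_i$ with $\phi(W_i)/W_i\le4^{-j}$, all of whose prime factors exceed $2W_{i+1}$ and $\max_{i'}h_{i'}$.
\item Choose a large $n_0$ with $n_0\equiv1\pmod\Pi$ and $n_0\equiv-h_i\pmod{W_i}$ for all $i$, such that the numbers $n_i=n_0+h_i$ satisfy
\[
\sum_{i=1}^{2^j}\ \sum_{p\mid n_i,\ p\nmid W_i}\frac1p\ll2^{-j}.
\]
\end{enumerate}
To justify (c), note that no prime factor of $\Pi$, or of $W_{i'}$ with $i'\ne i$, divides $n_i$. So the mean of the double sum over the progression is at most $2^j\sum_{p>4^j}p^{-2}$, and there are arbitrarily large choices of $n_0$.

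As in the example of Duffin and Schaeffer \cite{DS}, we give many divisors of one integer the same radius:
\[
\psi(n_i/v)=\frac1{4v}\qquad(1\le i\le2^j,\ v\mid W_i,\ v>1).
\]
Call these denominators the $i$-th group. If $n_0$ is large, they exceed those of the earlier blocks. By (b), those in the $i$-th group are less than $n_0/W_{i+1}$. Thus the groups occur in the order $i=1,2,\dots,2^j$.

The $i$-th group counts the fractions $a/n_i$ within $1/(4n_i)$ of $\alpha$ for which $\gcd(a,n_i)$ is a divisor of $W_i$ other than $1$. This condition can fail only if $\gcd(a,W_i)=1$, or $p^2\mid a$ for some $p\mid W_i$, or $a$ and $n_i$ share a prime not dividing $W_i$. Hence, outside a set of $\alpha$ of measure $O(2^{-j})$, the $i$-th group contributes exactly $\un_{\|n_i\alpha\|\le1/4}$ to $N$ for every $i$. Likewise, the first $k$ groups contribute $k/2+O(1)$ to $\Psi$.

Let $\CE_j$ be the set of $\alpha\in[0,1]$ for which \eqref{eq:large} holds at $\beta=n_0\alpha$, $\theta=(d_1\alpha,d_2\alpha)$. It is a finite union of intervals. By Weyl's criterion, this point becomes equidistributed, for $\alpha$ in any fixed interval, as $d_1$, $d_2/d_1$ and $n_0/d_2$ tend to infinity. We can therefore arrange that $\CE_j$ has relative measure $\gg1/(j\log j)$ in each non-null atom of the algebra generated by the earlier $\CE_{j'}$. Since $\sum1/(j\log j)=\infty$, almost every $\alpha$ lies in infinitely many $\CE_j$. Almost every $\alpha$ also avoids all but finitely many of the exceptional sets.

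For such $\alpha$ and infinitely many $j$, the difference $N-\Psi$ changes by $\gg2^{j/2}(j/\log j)^{3/2}$ within the $j$-th block, where $\Psi\asymp2^j$. This gives the stated lower bound.

Finally, the denominators in the $j$-th block have no prime factor up to $4^j$. So only blocks with $4^j<\Psi(Q)$ contribute to \eqref{eq:tame}, and their total mass is $O(\Psi(Q)^{1/2})$. Thus $\psi$ is tame.
\end{proof}

\section{Concluding remarks and a counterexample to a linear variance bound}\label{sec:conclusion}

For pairwise independent events the variance would be at most $\Psi$. We now show that no bound $\Var(\psi)\ll\Psi$ holds. The reason is that $U$ need not spread a function whose support is almost invariant under multiplication by the small primes.

\begin{proof}[Proof of Theorem \ref{thm:var}(b)]
Let $P$ be large, and use the notation of Section \ref{sec:U}. Put $z_p=e(k/3)$ when $p$ is the $k$-th prime. We have
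\[
\frac{\mathrm d}{\mathrm dt}\log U(z^t)=2i\operatorname{Re}\sum_{l\ge1}\sum_{p\le P}z_p^l\,p^{-l/2+ilt}\log p .
\]
The terms with $l\ge3$ converge absolutely, and $z_p$ and $z_p^2$ have bounded partial sums. So this derivative is $O(1)$ for $|t|\le1$, uniformly in $P$. By Fej\'er's formula, the sum
\[
\sum_\tau U[\tau]z(\tau)\max\{0,1-|\log\tau|/C\}
\]
is the mean of $U(z^{t/C})$ against a fixed probability density in $t$. We may thus fix an absolute constant $C$ for which its modulus is at least $3/4$.

Let $H=\lceil e^{P^2}\rceil$ and $\CB=\{\prod_{p\le P}p^{j_p}:1\le j_p\le H\}$. For $u\in\R$, let $\CS_u=\CB\cap[e^u,e^{u+C}]$ and $g_u(\xi)=\overline{z(\xi)}\un_{\CS_u}(\xi)$. Then $\int\|g_u\|^2\dee u=C\#\CB$ and
\[
\int\langle Ug_u,g_u\rangle\dee u=\sum_\tau U[\tau]z(\tau)\max\{0,C-|\log\tau|\}\,\#(\CB\cap\tau^{-1}\CB).
\]
Here $\#(\CB\cap\tau^{-1}\CB)=(1+O(\Omega(\tau)/H))\#\CB$, and $\sum_\tau|U[\tau]|\Omega(\tau)\le e^{O(P)}$. So there is a $u$ with $\CS_u\ne\emptyset$ and $|\langle Ug_u,g_u\rangle|\ge\#\CS_u/2$.

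Every element of $\CB$ is divisible by all primes $p\le P$. Hence $e^{u/2}g_u=f_a$ for some $a$ with $|a|\le\un_{\CS_u}$. By \eqref{eq:UF} and Cauchy-Schwarz,
\[
\sum_{n\in\CS_u}|F_a(n)|^2/n^2\gg\#\CS_u .
\]
By convexity, as in Lemma \ref{lem:order}, the same holds with $a=\un_\CS$ for some $\CS\subseteq\CS_u$.

Take $\psi(q)=\frac14qe^{-u-C}\un_\CS(q)$. Then \eqref{eq:parseval} gives $\Var(\psi)\gg\#\CS_u$, while $\Psi\le\varpi\#\CS_u$. Thus $\Var(\psi)\gg\Psi\log P$, and $\log\Psi\le\log\#\CB\le P^3$. Finally, $\Psi\to\infty$ with $P$, by Theorem \ref{thm:var}(a).
\end{proof}

The largest possible size of $\Var(\psi)/\Psi$ therefore lies between a multiple of $\log\log\Psi$ and $(\log\Psi)^{1/3+o(1)}$. The exponent $1/3$ enters only through the degree $d_0$ of the truncation in Stage 3 of Section \ref{sec:wide}. A bound $\Var(\psi)\le\Psi(\log\Psi)^{o(1)}$ for all $\psi$ would remove the tameness condition from Theorem \ref{thm:tame}(a). We do not know whether such a bound holds.

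\end{document}
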